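\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newcommand{\R}{{\mathbf R}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}

\title{The Inhomogeneous Markov Spectrum of a Product of Linear Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

For a lattice $\Lambda\subset\R^n$ and a point $z\in\R^n$, the quantity
\[
m(\Lambda,z)=\inf_{v\in\Lambda}|\Nm(z+v)|,\qquad \Nm(z)=z_1z_2\cdots z_n,
\]
records how small a product of $n$ inhomogeneous linear forms can be made at integer points. Choosing the worst shift and normalising, we put
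\[
\mu(\Lambda)=\frac{1}{\det\Lambda}\,\sup_{z\in\R^n}m(\Lambda,z),\qquad
\cS_n=\{\mu(\Lambda):\Lambda\subset\R^n\text{ a lattice}\}.
\]
The set $\cS_n$ is the \emph{inhomogeneous Markov spectrum} in dimension $n$ (see \cite{Sh11}). Minkowski's conjecture asserts that its largest element is $\mu(\Z^n)=2^{-n}$. Cassels asked whether its infimum is $0$ when $n\ge3$ \cite[p.~307]{CaBook}, and Shapira \cite{Sh11} proved that it is. We take up the problem of which numbers between these two extremes occur. From dimension seven onwards, all of them do.

\begin{thm}\label{thm:main}
For every $n\ge7$ the set $\cS_n$ contains $[0,2^{-n}]$. Consequently $\cS_n=[0,2^{-n}]$ for $7\le n\le10$, and for every larger $n$ for which Minkowski's conjecture holds.
\end{thm}

In lower dimensions we obtain an interval ending at Minkowski's constant. Put
\[
I_n=\begin{cases}
[\frac{23}{24}\,2^{-n},\,2^{-n}]&\text{if $n=2,3$,}\\[2pt]
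[2^{-n-1},\,2^{-n}]&\text{if $n=4,5,6$,}\\[2pt]
[0,\,2^{-n}]&\text{if $n\ge7$.}
\end{cases}
\]

\begin{thm}\label{thm:low}
For every $n\ge2$ the set $\cS_n$ contains $I_n$. In particular, each number in $[\frac{23}{96},\frac14]$ is the inhomogeneous minimum of an indefinite binary quadratic form of discriminant $1$.
\end{thm}

For $n\ge3$ the lattices used in these theorems are direct sums. Their values are nevertheless approached by lattices from number fields. If $L$ is a full module of discriminant $d(L)$ in a totally real field $K$, its \emph{Euclidean minimum} is
\[
E(L)=\sup_{\xi\in K}\ \inf_{\gamma\in L}|N_{K/\Q}(\xi+\gamma)|.
\]

\begin{thm}\label{thm:alg}
Let $n\ge2$. Every point of $I_n$ is a limit of numbers $E(L)/\sqrt{d(L)}$, where $L$ is a full module in a totally real field of degree $n$. If $n\ge8$ the modules may be taken to be orders. If $n=2$ they may be taken to be the rings of integers of real quadratic fields.
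\end{thm}

We do not determine $\cS_n$ for $2\le n\le6$, and for $n\ge3$ our method does not give maximal orders.

\subsection{History}

Minkowski proved that $\cS_2\subset[0,\frac14]$. The corresponding bound $2^{-n}$ is known for $n\le10$. We refer to McMullen \cite{McM} for $n\le6$, to Hans-Gill, Raka and Sehmi \cite{HRS7,HRS8} for $n=7,8$, and to Kathuria and Raka \cite{KR9,KR10} for $n=9,10$. Davenport \cite{Da} showed that $\cS_2$ is bounded below by $1/128$, and many individual elements of $\cS_2$ were computed in the series of papers beginning with \cite{BSD}. Cassels \cite{Ca52} showed that, for every $n$, the value $2^{-n}$ is approached by lattices from totally real fields. Theorem~\ref{thm:alg} extends his result from one point to an interval. At the other end, Shapira \cite{Sh11} proved that $\mu(\Lambda)=0$ for almost every lattice when $n\ge3$. We know of no earlier proof that any of the sets $\cS_n$ has an interior point.

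Intervals in spectra go back to Hall \cite{Hall}, who obtained one in the Lagrange spectrum by writing numbers as sums of two continued fractions with restricted digits. In inhomogeneous approximation, intervals are known when the shift is a free parameter \cite{Ba56,CuMP,CrMP}. Those results give no element of $\cS_n$, because the shift in the definition of $\mu$ has to be the worst one. Our assembly of a ray from overlapping multiples of a fixed interval does have a counterpart in \cite{CrMP}.

The proof of Theorem~\ref{thm:main} uses $7=2+2+3$. One binary factor moves through a short interval, a second enlarges this to an interval whose endpoints have ratio $2$, and a ternary factor reaches every dyadic scale. The short interval requires a decomposition of Hall's type in which all digits are large and even. We obtain it by choosing digits for the two summands in turn, a device that Shulga introduced for regular continued fractions \cite{Shu1} and applied to the Dirichlet spectrum of the $L_1$ norm \cite{Shu2}. The upper bound for binary forms is an inequality of Barnes \cite{Ba50}, which we reprove. The number fields in Section~\ref{sec:alg} are of the kind used by Cassels \cite{Ca52} and by Shapira \cite{Sh17}.

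\section{Elementary properties of $\mu$}

Call a lattice \emph{rational} if it lies in $\Q^n$. We write $\cR_n$ for the set of values of $\mu$ on rational lattices, and
\[
\cT_n=\cS_n\cap\overline{\cR_n}.
\]
We shall show that $I_n\subset\cT_n$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item The function $\mu$ is unchanged by invertible diagonal matrices and by permutations of the coordinates.
\item $\mu(\Lambda\oplus\Lambda')=\mu(\Lambda)\mu(\Lambda')$. Hence $\cT_n\cT_{n'}\subset\cT_{n+n'}$, and $\cT_1=\{\frac12\}$.
\item If $\Lambda'$ has index $2$ in $\Lambda$, then $\mu(\Lambda')\ge\frac12\mu(\Lambda)$.
\item If $g_j\to g$ in $\mathrm{GL}_n(\R)$, then $\limsup\mu(g_j\Z^n)\le\mu(g\Z^n)$.
\item If $\Lambda$ is rational, then $m(\Lambda,z)$ is continuous in $z$ and is not identically zero.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (1) and (2) are immediate from the definitions. For (3), note that $m(\Lambda',z)\ge m(\Lambda,z)$ and $\det\Lambda'=2\det\Lambda$.

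For (4), pass to a subsequence along which $\mu(g_j\Z^n)$ tends to its upper limit. Choose $z_j\in[0,1]^n$ with $m(g_j\Z^n,g_jz_j)>|\det g_j|\,\mu(g_j\Z^n)-1/j$. We may assume that $z_j\to z$. For each $v\in\Z^n$ we then have
\[
|\det g|\lim\mu(g_j\Z^n)\le\lim|\Nm(g_j(z_j+v))|=|\Nm(g(z+v))|,
\]
and we take the infimum over $v$.

For (5), choose a positive integer $c$ with $c\Z^n\subset\Lambda$. Then
\[
m(\Lambda,z)=\min_{v\in\Lambda/c\Z^n}\ \prod_{i=1}^n\operatorname{dist}(z_i+v_i,c\Z),
\]
and both assertions follow.
\end{proof}

\section{The even continued fraction expansion of a binary form}

For $x,y\in(-1,1)$ let
\[
\Lambda(x,y)=\{(X-xY,\;Y-yX):X,Y\in\Z\},
\]
a lattice of determinant $1-xy$. We write $\mu(x,y)$ for $\mu(\Lambda(x,y))$. The associated form of discriminant $1$ is
\[
f_{x,y}(X,Y)=\frac{(X-xY)(Y-yX)}{1-xy}.
\]
In terms of the increasing function $\varphi(x)=x/(1-x)$,
\begin{equation}\label{eq:values}
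f_{x,y}(1,1)=\frac1{1+\varphi(x)+\varphi(y)},\qquad
f_{x,y}(1,-1)=\frac{-1}{1+\varphi(-x)+\varphi(-y)}.
\end{equation}

\begin{defn}
A \emph{chain} is a sequence of pairs $(x_i,y_i)\in(-1,1)^2$ connected by nonzero even integers $a_i$, its \emph{digits}, through the relations
\begin{equation}\label{eq:chain}
x_{i-1}=\frac1{a_i-x_i},\qquad y_i=\frac1{a_i-y_{i-1}}.
\end{equation}
The index $i$ runs either through $\Z$ or through a finite range $i_-\le i\le i_+$ containing $0$. In the finite case we require $y_{i_-}=0$ and $x_{i_+}=0$.
\end{defn}

Any finite word $a_{i_-+1},\dots,a_{i_+}$ of nonzero even integers determines a chain, and its entries are rational. We display such a word with a bar between $a_0$ and $a_1$. The number $x_0$ is the negative continued fraction read to the right of the bar, and $y_0$ is the one read to the left.

Write $f_i=f_{x_i,y_i}$, and suppose that $X_{i-1}+X_{i+1}=a_iX_i$. By \eqref{eq:chain},
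\begin{align*}
X_i-x_{i-1}X_{i-1}&=x_{i-1}(X_{i+1}-x_iX_i),&
1-x_{i-1}y_{i-1}&=x_{i-1}(a_i-x_i-y_{i-1}),\\
X_i-y_iX_{i+1}&=y_i(X_{i-1}-y_{i-1}X_i),&
1-x_iy_i&=y_i(a_i-x_i-y_{i-1}).
\end{align*}
Therefore
\begin{equation}\label{eq:shift}
f_{i-1}(X_i,X_{i-1})=f_i(X_{i+1},X_i)
=\frac{(X_{i+1}-x_iX_i)(X_{i-1}-y_{i-1}X_i)}{a_i-x_i-y_{i-1}}.
\end{equation}
Thus all the forms of a chain are equivalent. Since the digits are even, these equivalences preserve the set of pairs of odd integers.

\section{Calculation of $\mu$ from a chain}

For a chain we put
\[
s_i=\varphi(x_i)+\varphi(y_i),\qquad
s_i'=\varphi(-x_i)+\varphi(-y_i),\qquad
h=\sup_i\max(s_i,s_i').
\]
The chains we use all have $h<\infty$. The lower bound for $\mu$ will come from the shift $(X,Y)=(\frac12,\frac12)$.

\begin{lem}\label{lem:lower}
For all odd integers $X$ and $Y$ we have $|f_0(X,Y)|\ge1/(1+h)$.
\end{lem}

\begin{proof}
Put $(X_1,X_0)=(X,Y)$ and extend in both directions by the recurrence $X_{i-1}+X_{i+1}=a_iX_i$. For a finite chain this defines $X_i$ for $i_-\le i\le i_++1$. Every $X_i$ is odd. Choose $i$ for which $|X_i|$ is least.

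Suppose first that $X_{i-1}$ and $X_{i+1}$ are both defined, and let $\rho=X_{i-1}/X_i$. Then $|\rho|\ge1$ and $|a_i-\rho|\ge1$. By \eqref{eq:shift}, $f_0(X,Y)=X_i^2F(\rho)$, where
\[
F(\rho)=\frac{(a_i-\rho-x_i)(\rho-y_{i-1})}{a_i-x_i-y_{i-1}}.
\]
The quadratic $F$ has one zero in each of the disjoint intervals $(-1,1)$ and $(a_i-1,a_i+1)$. The function $|F|$ is concave between the zeros and monotonic on either side of them. So its minimum outside the two intervals is taken at one of their four endpoints. The values of $F$ there are $f_{i-1}(1,\pm1)$ and $f_i(\pm1,1)$. By \eqref{eq:values}, each has absolute value at least $1/(1+h)$.

Suppose next that $i=i_++1$, and write $y=y_{i_+}$. Since $x_{i_+}=0$,
\[
|f_0(X,Y)|=|X_i(X_{i-1}-yX_i)|\ge1-|y|=\frac1{1+\varphi(|y|)}\ge\frac1{1+h}.
\]
The case $i=i_-$ is symmetric.
\end{proof}

The next lemma, a case of Barnes's inequality \cite{Ba50}, deals with all shifts at once.

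\begin{lem}\label{lem:upper}
Suppose that
\begin{equation}\label{eq:barnes}
\max(|x|,|y|)\le(1-x)(1-y).
\end{equation}
Then $\mu(x,y)\le\frac14\,(1+\varphi(x)+\varphi(y))^{-1}$.
\end{lem}

\begin{proof}
Put $c=(1-x)(1-y)$. The basis vectors $(1,-y)$ and $(-x,1)$ of $\Lambda(x,y)$, and their sum, all satisfy $|\Nm|\le c$. For any $z$, the plane is tiled by triangles with vertices in $z+\Lambda(x,y)$ and with these three vectors, up to sign, as sides. Let $V_1,V_2,V_3$ be the vertices of a closed triangle containing the origin, and suppose that $|\Nm V_i|>c/4$ for each $i$.

Two of the three norms have the same sign, so the corresponding vertices lie in the same open quadrant or in opposite ones. If they lie in the same quadrant, then the third vertex lies in the opposite one, because the triangle contains the origin. In either case some $V_i$ and $V_j$ lie in opposite quadrants. The Cauchy--Schwarz inequality gives
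\[
|\Nm(V_i-V_j)|^{1/2}\ge|\Nm V_i|^{1/2}+|\Nm V_j|^{1/2}>c^{1/2},
\]
which is impossible. Hence $m(\Lambda(x,y),z)\le c/4$. Now divide by $1-xy$.
\end{proof}

Condition \eqref{eq:barnes} holds in particular for $x,y\in[0,\frac14]$. The two lemmas together give the following.

\begin{thm}\label{thm:calc}
If the pair $(x_0,y_0)$ of a chain satisfies \eqref{eq:barnes}, then
\[
\frac1{4(1+h)}\le\inf_{X,Y\in\Z}\bigl|f_0\bigl(X+\tfrac12,Y+\tfrac12\bigr)\bigr|
\le\mu(x_0,y_0)\le\frac1{4(1+s_0)}.
\]
\end{thm}

\section{The Binary Case}

By Theorem~\ref{thm:calc}, we need words in which $s_0$ takes a prescribed value and is not exceeded by any other $s_i$ or $s_i'$.

\subsection{An interval in $\cT_2$}

\begin{lem}\label{lem:algorithm}
Let $t\ge23$ be real. There is a sequence of finite words, all of whose digits have absolute value at least $24$, with the following properties.
\begin{enumerate}
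\item For each word, $x_0,y_0\in[0,\frac14]$ and $h\le\max(s_0,1/t)$.
\item Along the sequence, $(x_0,y_0)$ converges and $s_0\to1/t$.
\end{enumerate}
\end{lem}

\begin{proof}
We choose even integers $d_1,d_2,d_3,\dots$ and place them alternately to the right and left of the bar:
\[
\dots,d_6,d_4,d_2\mid d_1,d_3,d_5,\dots.
\]
For the word formed from $d_1,\dots,d_J$, write $\xi_{2i+1}=x_i$ and $\xi_{2i+2}=y_{-i}$ for $i\ge0$. Then $\xi_{J+1}=\xi_{J+2}=0$ and
\begin{equation}\label{eq:xi}
\xi_j=\frac1{d_j-\xi_{j+2}}\qquad(1\le j\le J).
\end{equation}

\emph{The choice of digits.}
The equation $\varphi(\xi_1)+\varphi(\xi_2)=1/t$ is the case $j=1$ of
\begin{equation}\label{eq:Ej}
(1-p_j\xi_j)(1-q_j\xi_{j+1})=k_j\xi_j\xi_{j+1},
\end{equation}
with $p_1=q_1=t+1$ and $k_1=t^2$. Write $d_j=p_j+\delta_j$. Substituting \eqref{eq:xi} into \eqref{eq:Ej} gives
\[
(\delta_j-\xi_{j+2})(1-q_j\xi_{j+1})=k_j\xi_{j+1}.
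\]
If $\delta_j\ne0$, this is equivalent to the case $j+1$ of \eqref{eq:Ej}, with
\begin{equation}\label{eq:rec}
p_{j+1}=q_j+\frac{k_j}{\delta_j},\qquad
q_{j+1}=\frac1{\delta_j},\qquad
k_{j+1}=\frac{k_j}{\delta_j^2}.
\end{equation}
We define the even integers $d_j$ by \eqref{eq:rec} and the requirements
\[
\delta_1\in(0,2],\qquad
\delta_2\in[-\tfrac85,\tfrac25),\qquad
\delta_j\in[-1,1)\quad(j\ge3).
\]
If some $\delta_J$ is zero, the process stops with $d_J$. Otherwise we use the words $d_1,\dots,d_J$ for all $J\ge3$.

\emph{The size of the digits.}
We have $d_1>t+1\ge24$. Since $p_2=t+1+t^2/\delta_1$,
\begin{equation}\label{eq:d2}
\frac{t^2}2<d_2<t+\frac75+\frac{t^2}{\delta_1}.
\end{equation}
Put $\kappa=25t^2/256$. As $t\ge23$, we have $\kappa\ge2t+4$. We claim that, as long as the process continues,
\begin{equation}\label{eq:inv}
k_j\ge\kappa,\qquad k_j-|q_j|\ge\kappa-1,\qquad|p_j|\ge\kappa-1\qquad(j\ge3).
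\end{equation}
For $j=3$ we use $\delta_1\le2$, $|\delta_2|\le\frac85$ and $k_2=t^2/\delta_1^2\ge t^2/4$. These give $k_3\ge\kappa$ and
\begin{align*}
k_3-|q_3|&=\frac1{|\delta_2|}\Bigl(\frac{k_2}{|\delta_2|}-1\Bigr)\ge\kappa-\frac58,\\
|p_3|&\ge\frac1{\delta_1}\Bigl(\frac{t^2}{\delta_1|\delta_2|}-1\Bigr)\ge\frac{5t^2}{32}-\frac12\ge\kappa-1.
\end{align*}
If \eqref{eq:inv} holds for some $j\ge3$, then $|\delta_j|\le1$ gives $k_{j+1}\ge k_j$, $|p_{j+1}|\ge k_j-|q_j|$, and
\[
k_{j+1}-|q_{j+1}|=\frac1{|\delta_j|}\Bigl(\frac{k_j}{|\delta_j|}-1\Bigr)\ge\kappa-1.
\]
This proves the claim. Together with \eqref{eq:d2}, it shows that
\begin{equation}\label{eq:large}
|d_j|\ge2t+2\qquad(j\ge2).
\end{equation}

\emph{Proof of} (1).
The digits $d_1$ and $d_2$ are positive and large, so $x_0$, $y_0$ and $y_1$ lie in $(0,\frac14)$. The only entries of the chain whose continued fraction begins with $d_1$ are $x_0$ and $y_1$. By \eqref{eq:large}, every other entry $u$ has $|u|\le1/(2t+1)$, and so $\varphi(\pm u)\le1/(2t)$. It follows that $s_i\le1/t$ for $i\ne0,1$, and that $s_i'\le1/t$ for all $i$.

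It remains to show that $s_1\le s_0$. We have
\[
s_0=\varphi(y_0)+\frac1{d_1-1-x_1},\qquad
s_1=\varphi(x_1)+\frac1{d_1-1-y_0}.
\]
The function $\varphi(u)-1/(d_1-1-u)$ is increasing on $(-1,1)$, so it suffices to prove that $x_1\le y_0$. If $\delta_2=0$, then $x_1=0$. Otherwise
\[
p_3=\frac1{\delta_1}\Bigl(1+\frac{t^2}{\delta_1\delta_2}\Bigr).
\]
If $\delta_2<0$, then $p_3<0$, so $d_3<0$ and $x_1<0$. If $0<\delta_2<\frac25$, then $d_3>\frac54t^2/\delta_1-1$. By \eqref{eq:d2},
\[
d_3-d_2>\frac{t^2}8-t-\frac{12}5>2,
\]
and hence $x_1<1/(d_3-1)<1/(d_2+1)<y_0$.

\emph{Proof of} (2).
If the process stops at $J$, then $\xi_J=1/p_J$ and $\xi_{J+1}=0$ satisfy \eqref{eq:Ej} for $j=J$. Hence $s_0=1/t$, and we take the constant sequence consisting of this word.

Suppose that the process does not stop. The values $\xi_{J+1}=1/p_{J+1}$ and $\xi_{J+2}=0$ satisfy \eqref{eq:Ej} for $j=J+1$. Starting from them, \eqref{eq:xi} produces an exact solution of $\varphi(\xi_1)+\varphi(\xi_2)=1/t$. Each map $u\mapsto1/(d_j-u)$ sends $[-1,1]$ into $[-\frac1{23},\frac1{23}]$ and has derivative at most $23^{-2}$ there. So $(x_0,y_0)$ converges as $J\to\infty$, and replacing $1/p_{J+1}$ by $0$ changes $\xi_1$ and $\xi_2$ by $o(1)$. Thus $s_0\to1/t$.
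\end{proof}

\begin{thm}\label{thm:binary}
The set $\cT_2$ contains $[\frac{23}{96},\frac14]$.
\end{thm}

\begin{proof}
The value $\frac14$ is $\mu(\Z^2)$. Every other point of the interval is $\tau=\frac14(1+1/t)^{-1}$ for some $t\ge23$. For the words of Lemma~\ref{lem:algorithm}, Theorem~\ref{thm:calc} gives $\mu(x_0,y_0)\to\tau$. Hence $\tau\in\overline{\cR_2}$.

Let $(x,y)$ be the limit of the pairs $(x_0,y_0)$. Then $\mu(x,y)\ge\tau$ by Lemma~\ref{lem:basic}(4), and $\mu(x,y)\le\tau$ by Lemma~\ref{lem:upper}. Hence $\tau\in\cS_2$.
\end{proof}

\subsection{Elements of $\cR_2$}

In the next lemma $A$ and $B$ are odd integers or $\infty$, with $1/\infty=0$.

\begin{lem}\label{lem:short}
The number $\frac14(1+s)^{-1}$ belongs to $\cR_2$ if
\[
s=\frac1A+\frac1B\quad(A,B\ge3)\qquad\text{or}\qquad
s=1-\frac1A-\frac1B\quad(A,B\ge5).
\]
\end{lem}

\begin{proof}
By Theorem~\ref{thm:calc}, it is enough to find a word satisfying \eqref{eq:barnes} with $h=s_0=s$. In the words below, an infinite digit is to be omitted.

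In the first case take $(B+1\mid A+1)$. Then $x_0,y_0\in[0,\frac14]$ and $s_0=s$. No entry is negative, so every $s_i'\le0$. If $A$ is finite, then $x_1=0$ and
\[
s_1=\frac1{A-y_0}\le\frac1A+y_0\le s.
\]
In the same way $s_{-1}\le s$ if $B$ is finite.

In the second case take $(1-A\mid2,\,1-B)$. Here
\[
\varphi(x_0)=1-\frac1B,\quad\varphi(y_0)=-\frac1A,\quad
\varphi(x_1)=-\frac1B,\quad\varphi(y_1)=1-\frac1A,
\]
so $s_0=s_1=s\ge\frac35$. The entries $x_0$ and $y_1$ lie in $(0,\frac12]$. All the other entries lie in $[-\frac14,0]$, and each of the end pairs with index $-1$ or $2$ contains a zero. Thus every other $s_i$, and every $s_i'$, is at most $\varphi(\frac14)=\frac13$. Finally $(1-x_0)(1-y_0)\ge\frac12$, which gives \eqref{eq:barnes}.
\end{proof}

\begin{thm}\label{thm:four}
The set $\cT_4$ contains $[\frac1{32},\frac1{16}]$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:binary} and Lemma~\ref{lem:basic}(2), it suffices to show that the intervals $[1+s,\frac{24}{23}(1+s)]$ cover $[1,2]$ as $s$ runs through the values in Lemma~\ref{lem:short}.

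Let $U=\{0,\frac17,\frac19,\frac1{11},\dots\}$. The gaps of $U$ in $[0,\frac17]$ have length at most $\frac2{63}$, which is less than $\frac1{23}$. The available values of $s$ include the sets
\[
U,\qquad\tfrac17+U,\qquad\tfrac15+U,\qquad\tfrac13+U,
\]
whose convex hulls cover $[0,\frac{10}{21}]$. They also include the sets
\[
\tfrac45-U,\qquad\tfrac67-U,\qquad1-U,
\]
whose convex hulls cover $[\frac{23}{35},1]$. So these two ranges are dealt with. Between them we have the values $\frac13+\frac15=\frac8{15}$ and $1-\frac15-\frac15=\frac35$. As $s$ runs through $\frac{10}{21},\frac8{15},\frac35,\frac{23}{35}$, the successive ratios of $1+s$ are $\frac{161}{155}$, $\frac{24}{23}$ and $\frac{29}{28}$. None of them exceeds $\frac{24}{23}$.
\end{proof}

\section{The Algebraic Case}\label{sec:alg}

\subsection{Approximation of a rational lattice}

We show that every element of $\cR_n$ is a limit of normalised Euclidean minima. Fix $n\ge2$ and a lattice $\Lambda\subset\Z^n$, and index the coordinates by $k=0,\dots,n-1$, read modulo $n$. For a large integer $N$ put
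\[
P(X)=(X-N)(X-2N)\cdots(X-nN)-1.
\]
This polynomial is irreducible over $\Q$, by a familiar argument of Schur. Indeed, if $P=P_1P_2$ with monic integral factors of degree less than $n$, then $P_1+P_2$ vanishes at the $n$ points $iN$. So $P=-P_1^2$, which is not monic.

The polynomial $P$ changes sign on each interval $(iN-1,iN+1)$, and so has a root $\theta_i$ there. Thus a root $\theta$ generates a totally real field $K$ of degree $n$, with embeddings $\sigma_i:\theta\mapsto\theta_i$. We write $\sigma=(\sigma_1,\dots,\sigma_n)$. The numbers $\varepsilon_j=\theta-jN$ have product $1$, so they are units of $\Z[\theta]$. They satisfy
\begin{equation}\label{eq:units}
|\sigma_i(\varepsilon_i)|<1,\qquad \tfrac12N\le|\sigma_i(\varepsilon_j)|\le nN\quad(i\ne j).
\end{equation}
Modulo $N\Z[\theta]$ we have $\varepsilon_j\equiv\theta$ and $\theta^n\equiv1$. Define
\[
L_N=\Bigl\{\sum_{k=0}^{n-1}v_k\theta^k:v\in\Lambda\Bigr\}.
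\]

\begin{defn}
A \emph{frame} consists of a bijection $\pi:\Z/n\Z\to\{1,\dots,n\}$ and units $e_k$ of $\Z[\theta]$, for $k\in\Z/n\Z$, such that
\[
e_{k+1}=\varepsilon_{\pi(k)}e_k,\qquad e_k\equiv\theta^k\pmod{N\Z[\theta]}.
\]
\end{defn}

Any $\pi$, together with $e_0=1$, gives a frame. For $0\le k<n$, the ratio $e_k/e_0$ is a monic polynomial of degree $k$ in $\theta$. Hence every frame is a basis of $\Z[\theta]$. Given a frame and $\xi\in K$, we define vectors $x\in\Q^n$ and $Y\in\R^n$ by
\[
\xi=\sum_kx_ke_k,\qquad Y_k=\sigma_{\pi(k)}(\xi/e_k).
\]

\begin{lem}\label{lem:frame}
In parts (1) and (2) below, the implied constant and $C$ depend only on $n$.
\begin{enumerate}
\item $Y=Bx$, where the matrix $B=I+O(1/N)$ depends only on $N$ and $\pi$. Moreover
\[
\frac{|N_{K/\Q}\,\xi|}{\sqrt{d(L_N)}}=\frac{|\Nm Y|}{|\det B|\det\Lambda}.
\]
\item For every $\xi\in K$ there is a frame in which $|x_k|\le C|Y_k|$ for all $k$.
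\item If $b$ is a positive integer and $b\xi\in\Z[\theta]$, then $x$ is congruent modulo $(N/b)\Z^n$ to the coordinate vector of $\xi$ in the basis $1,\theta,\dots,\theta^{n-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The coefficient of $x_{k-j}$ in $Y_k$, for $0\le j<n$, is
\[
\sigma_{\pi(k)}\bigl(\varepsilon_{\pi(k-j)}\cdots\varepsilon_{\pi(k-1)}\bigr)^{-1}.
\]
This is $1$ for $j=0$, and it is $O(N^{-j})$ by \eqref{eq:units}. Put $\Pi=\prod_k|\sigma_{\pi(k)}(e_k)|$. Then $|N_{K/\Q}\,\xi|=\Pi\,|\Nm Y|$, and the lattice $\sigma(\Z[\theta])$ has determinant $\Pi\,|\det B|$. The module $L_N$ has index $\det\Lambda$ in $\Z[\theta]$, and the formula follows.

(2) For $0\le j<n$, the ratio $e_{k-j}/e_{k+1}$ is a product of $n-1-j$ of the units $\varepsilon_i$. It is therefore a monic polynomial of that degree in $\theta$. By Euler's formula, $\Tr(\theta^r/P'(\theta))$ is $0$ for $0\le r<n-1$ and is $1$ for $r=n-1$. Hence
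\[
x_k=\Tr\frac{\xi}{e_{k+1}P'(\theta)}
=\sum_{j=0}^{n-1}Y_{k-j}\,\sigma_{\pi(k-j)}\Bigl(\frac{e_{k-j}}{e_{k+1}P'(\theta)}\Bigr).
\]
Since $|P'(\theta_i)|\ge(N-2)^{n-1}$, the bounds \eqref{eq:units} give, in every frame,
\begin{equation}\label{eq:inverse}
|x_k|\ll_n\sum_{j=0}^{n-1}N^{-j}|Y_{k-j}|.
\end{equation}

Now choose a frame that minimises $\sum_k|Y_k|$. One exists, because there are finitely many matrices $B$, all invertible, and $x$ lies in a fixed lattice $b^{-1}\Z^n$. We claim that in this frame
\begin{equation}\label{eq:reduced}
|Y_{k-1}|\le2nN|Y_k|\qquad\text{for all }k.
\end{equation}
Given $k$, interchange $\pi(k-1)$ and $\pi(k)$, and replace $e_k$ by $\varepsilon_{\pi(k)}e_{k-1}$. The result is again a frame. Only two coordinates of $Y$ change, and they become
\[
Y_{k-1}'=Y_k\,\sigma_{\pi(k)}(\varepsilon_{\pi(k-1)}),\qquad
Y_k'=Y_{k-1}\big/\sigma_{\pi(k-1)}(\varepsilon_{\pi(k)}).
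\]
If \eqref{eq:reduced} failed for $k$, then by \eqref{eq:units} both would have absolute value less than $\frac12|Y_{k-1}|$, contrary to minimality. So \eqref{eq:reduced} holds, and with \eqref{eq:inverse} it gives (2).

(3) The numbers $bx_k$ are integers, and $b\xi\equiv\sum_kbx_k\theta^k\pmod{N\Z[\theta]}$.
\end{proof}

\begin{thm}\label{thm:approx}
As $N$ tends to infinity through the factorials,
\[
E(L_N)/\sqrt{d(L_N)}\to\mu(\Lambda).
\]
\end{thm}

\begin{proof}
For large $N$ we have $N\Z^n\subset\Lambda$. By Lemma~\ref{lem:frame}(3), $L_N$ then consists of those $\xi$ with $x\in\Lambda$, whichever frame is used. Thus $\sigma(L_N)$ is obtained from $B\Lambda$ by a diagonal matrix and a permutation of the coordinates. Since $B\to I$, parts (1) and (4) of Lemma~\ref{lem:basic} give
\[
\limsup\frac{E(L_N)}{\sqrt{d(L_N)}}\le\limsup\mu(B\Lambda)\le\mu(\Lambda).
\]

For the opposite inequality, take $z\in\Q^n$ with $\tau=m(\Lambda,z)>0$. By Lemma~\ref{lem:basic}(5), we can make $\tau/\det\Lambda$ as close to $\mu(\Lambda)$ as we please. Let $b$ be a common denominator of the coordinates of $z$, and take $N$ so large that $(N/b)\Z^n\subset\Lambda$.

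Let $\xi$ be any element of $\sum_kz_k\theta^k+L_N$, and choose a frame as in Lemma~\ref{lem:frame}(2). By part (3) of that lemma, $x\in z+\Lambda$. Hence $|\Nm x|\ge\tau$. In particular no $x_k$ vanishes, and so $|x_k|\ge1/b$ for each $k$.

Suppose that $|\Nm Y|<\tau$. Then $|\Nm x|<C^n\tau$, and therefore $|x_k|\le C^n\tau b^{n-1}$ for each $k$. It follows that $Y=x+O(1/N)$. So in every case
\[
|\Nm Y|\ge\tau-O(1/N),
\]
with an implied constant independent of $\xi$ and $N$. Lemma~\ref{lem:frame}(1) now gives
\[
\liminf E(L_N)/\sqrt{d(L_N)}\ge\tau/\det\Lambda.\qedhere
\]
\end{proof}

\subsection{Real quadratic fields}

To reach maximal orders when $n=2$, we place a word inside a symmetric period and vary one digit. The same device is used for regular continued fractions in \cite{Fr}.

\begin{thm}\label{thm:quadratic}
Every point of $[\frac{23}{96},\frac14]$ is a limit of numbers $E(\Z[\sqrt D])/\sqrt{4D}$ with $D>0$ squarefree and $D\equiv2\pmod4$.
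\end{thm}

\begin{proof}
Let $w$ be one of the words of Lemma~\ref{lem:algorithm}, and let $w^*$ be its reversal. For large positive integers $G$ and $H$, consider the doubly infinite chain whose digits have period
\[
2H,\ w,\ 2G,\ w^*,
\]
with the bar in a copy of $w$. This chain exists because the maps $u\mapsto1/(a_i-u)$ contract $[-1,1]$ into its interior.

As $G,H\to\infty$, each pair of this chain tends to a pair of the finite chain of $w$, possibly with its two entries interchanged. So $s_0$ and $h$ tend to their values for $w$. By Theorem~\ref{thm:calc} and Lemma~\ref{lem:algorithm}, it is now enough to prove the following: for each $G$ there are arbitrarily large $H$ for which $f_0$ is equivalent to $(DX^2-Z^2)/\sqrt{4D}$, with $D$ as in the statement. Note that the shift $(\frac12,\frac12)$ in Theorem~\ref{thm:calc} corresponds to an element of $\Q(\sqrt D)$.

The word $w,2G,w^*$ is a palindrome of odd length. The composite of its maps $u\mapsto1/(a_i-u)$ therefore has the form
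\[
u\mapsto\frac{p-ru}{q-pu},\qquad p^2-qr=1.
\]
Here $q\ne0$ is the continuant of the whole word, and $p$ and $r$ are the continuants obtained by deleting one or both end digits. A continuant of even digits is even precisely when its length is odd. So $q$ and $r$ are even.

Take an index $i$ at which the period begins, so that $a_i=2H$, and put $x=x_i$. By symmetry $y_{i-1}=x$. By periodicity, $x$ is the image of $1/(2H-x)$ under the map above. This says that $qx(2H-x)=2pH-r$, that is,
\[
(H-x)^2=D,\qquad D=H^2-\frac{2pH-r}q.
\]
With $X_i=X$ and $X_{i\pm1}=HX\pm Z$, the right side of \eqref{eq:shift} becomes $(DX^2-Z^2)/\sqrt{4D}$, as required.

It remains to choose $H$. Since $p$ and $q$ are coprime, there is an integer $H_0$ with $pH_0\equiv r/2\pmod{q/2}$. For $H=H_0+\frac12q\ell$, the number $D$ is a quadratic polynomial in $\ell$ with integer coefficients, and its discriminant is
\[
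(qH_0-p)^2-q^2H_0^2+q(2pH_0-r)=p^2-qr=1.
\]
Hence $D=(\alpha\ell+\beta)(\alpha'\ell+\beta')$ with integers satisfying $\alpha\beta'-\alpha'\beta=\pm1$. In particular the two factors are coprime for every $\ell$. One of $\alpha,\alpha'$ is odd, so $D\equiv2\pmod4$ on some residue class of $\ell$ modulo $4$.

Consider the first $T$ members of this class for which $H>0$. If $\varpi$ is an odd prime, then $\varpi^2$ divides $D$ for at most $2T/\varpi^2+2$ of them. It divides $D$ for none of them unless $\varpi\ll\sqrt T$, since it has to divide one of the linear factors. As $\sum_{\varpi\ge3}2/\varpi^2<\frac12$, a positive proportion of these $D$ are squarefree.
\end{proof}

\section{The full interval}

\subsection{Small values in dimension three}

We use one deep result, due to Shapira \cite{Sh11}: \emph{for $n\ge3$, almost every unimodular lattice $\Lambda\subset\R^n$ has $\mu(\Lambda)=0$}. We need only the existence of one such lattice in $\R^3$.

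\begin{lem}\label{lem:dyadic}
For $0<t\le\frac18$, the set $\cR_3$ meets $[t,2t)$.
\end{lem}

\begin{proof}
Choose $g\in\mathrm{SL}_3(\R)$ with $\mu(g\Z^3)=0$. The group $\mathrm{SL}_3(\R)$ is generated by elementary matrices, so $\mathrm{SL}_3(\Z[\frac12])$ is dense in it. By Lemma~\ref{lem:basic}(4), some $g'\in\mathrm{SL}_3(\Z[\frac12])$ has $\mu(g'\Z^3)<t$.

For large $k$, the lattice $2^kg'\Z^3$ lies in $\Z^3$ and has index $2^{3k}$. Hence there are lattices
\[
\Z^3=\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_{3k}=2^kg'\Z^3,
\]
each of index $2$ in the one before. We have $\mu(\Lambda_0)=\frac18\ge t$ and $\mu(\Lambda_{3k})<t$. Let $i$ be the last index with $\mu(\Lambda_i)\ge t$. By Lemma~\ref{lem:basic}(3), $\mu(\Lambda_i)\le2\mu(\Lambda_{i+1})<2t$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:low}]
We show that $I_n\subset\cT_n$. By Lemma~\ref{lem:basic}(2) we have $\frac12\cT_n\subset\cT_{n+1}$, so it is enough to treat $n=2$, $4$ and $7$. The first two cases are Theorems~\ref{thm:binary} and~\ref{thm:four}.

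Let $0<\tau\le2^{-7}$. Lemma~\ref{lem:dyadic} gives $\tau'\in\cR_3$ with $16\tau\le\tau'<32\tau$. Then $\tau/\tau'\in(\frac1{32},\frac1{16}]\subset\cT_4$, and so
\[
\tau=\tau'\cdot(\tau/\tau')\in\cT_3\cT_4\subset\cT_7.
\]
The value $0$ lies in $\cS_7$ by Shapira's theorem, and it lies in $\overline{\cR_7}$ as a limit of the values just obtained. Thus $I_7\subset\cT_7$.

The reverse inclusion $\cS_n\subset[0,2^{-n}]$ is Minkowski's conjecture, which is proved for $7\le n\le10$ in \cite{HRS7,HRS8,KR9,KR10}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
We have shown that $I_n\subset\overline{\cR_n}$. Every rational lattice has a multiple contained in $\Z^n$, so the first assertion follows from Theorem~\ref{thm:approx}. The last assertion is Theorem~\ref{thm:quadratic}.

Let $n\ge8$, so that $I_n=\frac12I_{n-1}\subset\frac12\overline{\cR_{n-1}}$. Given a lattice $\Lambda'\subset\Z^{n-1}$, choose a positive integer $c$ with $c\Z^{n-1}\subset\Lambda'$, and put $\Lambda=\Z\oplus c\Lambda'$. Then $\mu(\Lambda)=\frac12\mu(\Lambda')$. The corresponding modules $L_N$ contain $1$ and satisfy
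\[
\Z+c^2\Z[\theta]\subset L_N\subset\Z+c\Z[\theta].
\]
Any element of $L_N$ is thus an integer plus an element of $L_N\cap c\Z[\theta]$. The product of two elements of $c\Z[\theta]$ lies in $c^2\Z[\theta]\subset L_N$. So $L_N$ is closed under multiplication and is an order. By Theorem~\ref{thm:approx}, $E(L_N)/\sqrt{d(L_N)}\to\frac12\mu(\Lambda')$, and these limits are dense in $I_n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba50} E.~S. Barnes, \emph{Non-homogeneous binary quadratic forms}, Quart. J. Math. Oxford (2) \textbf{1} (1950), 199--210.

\bibitem{Ba56} E.~S. Barnes, \emph{On linear inhomogeneous Diophantine approximation}, J. London Math. Soc. \textbf{31} (1956), 73--79.

\bibitem{BSD} E.~S. Barnes and H.~P.~F. Swinnerton-Dyer, \emph{The inhomogeneous minima of binary quadratic forms (I)}, Acta Math. \textbf{87} (1952), 259--323.

\bibitem{Ca52} J.~W.~S. Cassels, \emph{The product of $n$ inhomogeneous linear forms in $n$ variables}, J. London Math. Soc. \textbf{27} (1952), 485--492.

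\bibitem{CaBook} J.~W.~S. Cassels, \emph{An Introduction to the Geometry of Numbers}, Springer, 1959.

\bibitem{CrMP} D.~J. Crisp, W. Moran and A.~D. Pollington, \emph{The inhomogeneous Hall's ray}, arXiv:1203.4295.

\bibitem{CuMP} T.~W. Cusick, W. Moran and A.~D. Pollington, \emph{Hall's ray in inhomogeneous Diophantine approximation}, J. Austral. Math. Soc. Ser. A \textbf{60} (1996), 42--50.

\bibitem{Da} H. Davenport, \emph{Indefinite binary quadratic forms, and Euclid's algorithm in real quadratic fields}, Proc. London Math. Soc. (2) \textbf{53} (1951), 65--82.

\bibitem{Fr} C. Friesen, \emph{On continued fractions of given period}, Proc. Amer. Math. Soc. \textbf{103} (1988), 9--14.

\bibitem{Hall} M. Hall, Jr., \emph{On the sum and product of continued fractions}, Ann. of Math. (2) \textbf{48} (1947), 966--993.

\bibitem{HRS7} R.~J. Hans-Gill, M. Raka and R. Sehmi, \emph{On conjectures of Minkowski and Woods for $n=7$}, J. Number Theory \textbf{129} (2009), 1011--1033.

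\bibitem{HRS8} R.~J. Hans-Gill, M. Raka and R. Sehmi, \emph{On conjectures of Minkowski and Woods for $n=8$}, Acta Arith. \textbf{147} (2011), 337--385.

\bibitem{KR9} L. Kathuria and M. Raka, \emph{On conjectures of Minkowski and Woods for $n=9$}, Proc. Indian Acad. Sci. Math. Sci. \textbf{126} (2016), 501--548.

\bibitem{KR10} L. Kathuria and M. Raka, \emph{On conjectures of Minkowski and Woods for $n=10$}, Proc. Indian Acad. Sci. Math. Sci. \textbf{132} (2022).

\bibitem{McM} C.~T. McMullen, \emph{Minkowski's conjecture, well-rounded lattices and topological dimension}, J. Amer. Math. Soc. \textbf{18} (2005), 711--734.

\bibitem{Sh11} U. Shapira, \emph{A solution to a problem of Cassels and Diophantine properties of cubic numbers}, Ann. of Math. (2) \textbf{173} (2011), 543--557.

\bibitem{Sh17} U. Shapira, \emph{Full escape of mass for the diagonal group}, Int. Math. Res. Not. (2017), 4704--4731.

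\bibitem{Shu1} N. Shulga, \emph{On a conjecture of Cusick on a sum of Cantor sets}, arXiv:2411.17379.

\bibitem{Shu2} N. Shulga, \emph{The Dirichlet spectrum with respect to $L_1$ norm is $[\frac12,1]$}, arXiv:2606.08865.

\end{thebibliography}
\end{document}
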